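# Stable homology of the Torelli groups with integral coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $k$th integral homology groups of the Torelli groups of surfaces with one boundary component form, in large genus, a finitely generated FI-module of polynomial degree $3k$. This is representation stability with no prime inverted. We then compute these groups at every prime $p>3k+3$. The cohomology is a free module, on monomials in the twisted Mumford-Morita-Miller classes, over the cohomology of an explicit product of Eilenberg-Mac Lane spaces. The answer involves Bernoulli numbers and the algebraic K-theory of $\mathbb Z$. For instance, the $691$-primary torsion of the $21$st homology group is $(\mathbb Z/691)^2$ in large genus.

## Introduction

Let $\Sigma_{g,1}$ be a compact oriented surface of genus $g$ with one boundary component, let $\Gamma_{g,1}$ be its mapping class group, and put $H(g)=H_1(\Sigma_{g,1};\mathbb Z)$. The *Torelli group* $\mathcal I_{g,1}$ is the kernel of $\Gamma_{g,1}\to \mathrm{Sp}_{2g}(\mathbb Z)$. By Shapiro's lemma, its homology is that of $\Gamma_{g,1}$ with twisted coefficients in $\mathbb Z[\mathrm{Sp}_{2g}(\mathbb Z)]$. It is therefore the universal case of twisted homology with symplectic coefficients. In this paper, we determine how it depends on $g$ over the integers, and we compute it at all primes which are large compared with the degree.

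**Background on stable twisted cohomology.** By Madsen and Weiss [MW], the stable rational cohomology of $\Gamma_{g,1}$ is the polynomial algebra on the Mumford-Morita-Miller classes $e_i$. Kawazumi [Ka1, Ka2] introduced twisted analogues of these classes, which describe the stable cohomology with coefficients in the tensor powers of $H(g)$. Kawazumi and Soulié [KS1, KS2] use them to treat the rational homology of the unit tangent bundle and its exterior powers. They single out integral and mod $p$ computations as a next step.

**The homology of the Torelli groups.** The rational theory is now complete in a stable range. Kupers and Randal-Williams [KRW] computed the algebraic part of $H^*(\mathcal I_{g,1};\mathbb Q)$ from the twisted classes, assuming finite dimensionality. After the work of Minahan and Putman [MP] in degree two, Gaifullin [Ga] proved that $H_k(\mathcal I_{g,1};\mathbb Z)$ is finitely generated for $g\ge k+2$, and that transvections act unipotently on it. He deduced that [KRW] describes the whole stable rational cohomology, and that representation stability in the sense of Church and Farb [CF] holds over $\mathbb Q$.

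Much less is known integrally. Johnson [Jo] computed $H_1$, and Miller, Patzt and Wilson [MPW] proved central stability for $H_2$. The torsion exhibited so far is $2$-torsion; see [Jo, Vl]. Finite generation, unipotence and central stability together do not control growth: the modules $\mathbb F_p[H(g)/p]$ have all three properties and grow exponentially.

**Results.** Our first theorem is the integral form of representation stability, in every degree.

**Theorem A** (§3.1). *Fix $k\ge 0$. There is an integer $r$ such that, for all $g\ge r$, the group $H_k(\mathcal I_{g,1};\mathbb Z)$ is generated by the images of $\binom gr$ copies of $H_k(\mathcal I_{r,1};\mathbb Z)$, one for each choice of $r$ handles. Moreover:*

1. *The map $H_k(\mathcal I_{g,1};\mathbb Z)\to H_k(\mathcal I_{g+1,1};\mathbb Z)$ is injective for $g\gg0$.*
2. *For every field $\mathbb K$, the dimension of $H_k(\mathcal I_{g,1};\mathbb K)$ is given for $g\gg 0$ by a polynomial in $g$ of degree exactly $3k$.*
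3. *A single positive integer annihilates the torsion of $H_k(\mathcal I_{g,1};\mathbb Z)$ for all $g\ge k+2$.*

For the computation, fix $k\ge1$ and a prime $p>3k+3$, and put $R=\mathbb Z_{(p)}$. With $B_{2j}$ the Bernoulli numbers, define
$$T_j=R/B_{2j}R\ \oplus\ \big(K_{4j-2}(\mathbb Z)\otimes R\big),\qquad \mathbf E=\prod_{1\le j\le (k+4)/4}K(R,4j)\times K(T_j,4j-3).$$
The two summands of $T_j$ are finite of the same order. Define integers $\beta_b(g)$, for $b\le k$, by
$$\sum_b\beta_b(g)t^b\equiv\prod_{j\ge1}(1-t^{4j})\cdot\sum_b\dim H^b(\mathcal I_{g,1};\mathbb Q)\,t^b \pmod{t^{k+1}}.$$
For large $g$, these integers are known by [KRW, Ga].

**Theorem B** (§3.2). *For $g\gg0$, there is a map $B\mathcal I_{g,1}\to\mathbf E$ with the following property. For $\Lambda=R$ or $\mathbb F_p$, and in degrees at most $k$, the ring $H^*(\mathcal I_{g,1};\Lambda)$ is a free $H^*(\mathbf E;\Lambda)$-module. It has a basis of monomials in the twisted Mumford-Morita-Miller classes, with $\beta_b(g)$ elements in degree $b$. Furthermore,*
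$$H_k(\mathcal I_{g,1};\mathbb Z_{(p)})\cong\bigoplus_{b=0}^kH_{k-b}(\mathbf E;\mathbb Z_{(p)})^{\oplus\beta_b(g)}.$$

**Theorem C** (§3.3). *Fix $k\geq 1$ and let $g\gg0$. A prime $p>3k+3$ occurs in the torsion of $H_k(\mathcal I_{g,1};\mathbb Z)$ if and only if it divides the numerator of some $B_{2j}$ with $4j-3\le k$. In particular, no such prime occurs for $k\le20$, and the torsion of $H_{21}(\mathcal I_{g,1};\mathbb Z)$ at the primes greater than $66$ is $(\mathbb Z/691)^2$. The class $e_{11}$ has order $691$ in $H^{22}(\mathcal I_{g,1};\mathbb Z_{(691)})$ for $g\gg0$.*

We know of no earlier example of odd torsion in the stable homology of $\mathcal I_{g,1}$.

As in [KRW], we work backwards from homology groups which are accessible to the Madsen-Weiss method. Their argument rests on semisimplicity and Borel's vanishing theorem, both of which fail integrally. We use instead Putman's partial Torelli groups [Pu], together with two properties of the stable coinvariants of a coefficient system. They detect polynomiality at all primes (Proposition 2.4), and they are exact at large primes (Corollary 2.8).

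**Perspectives.** Our genus bounds are not effective, because we use noetherian arguments. At the primes $p\le 3k+3$, Theorem A applies but we do not compute the groups; Example 2.9 shows one obstacle. We do not know whether Theorem B extends to all degrees below about $2p$. Such an extension would produce $p$-torsion for every irregular prime $p$.

**Outline.** In §1, we recall coefficient systems and the stable homology theorems that we use. In §2, we study polynomiality and stable coinvariants. In §3, we prove Theorems A, B and C.

**Conventions and notations.** A *lattice* is a free abelian group of finite rank. It is *symplectic* if it carries a unimodular alternating form $\omega$, and its *genus* is then half its rank. For a prime $p$, we write $R=\mathbb Z_{(p)}$. The phrase "for $g\gg0$" allows a bound depending on the data already fixed. Groups with index $\infty$ are the unions over all $g$.

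## 1. Coefficient systems and cohomological structures

In this section, we fix our language and state the external results on which the proofs rely.

### 1.1. Coefficient systems

The lattice $H(g)$ is an orthogonal sum of hyperbolic planes, one for each handle. For a set $I$ of handles, $H(I)$ is the corresponding summand. We put $H(\infty)=\bigcup_gH(g)$ and $\mathrm{Sp}_\infty=\bigcup_g\mathrm{Sp}_{2g}(\mathbb Z)$. Automorphisms of a symplectic sublattice $A$ are extended by the identity on $A^\perp$. In $H(\infty)$, the group $\mathrm{Sp}(A^\perp)$ is taken inside $\mathrm{Sp}_\infty$.

Symplectic lattices are classified by their genus. Hence $\mathrm{Sp}(L)$ acts transitively on the isometric embeddings of a given symplectic lattice into $L$.

**Lemma 1.1.** (a) *Any $r$ vectors of a symplectic lattice lie in a symplectic sublattice of genus at most $r$.*

(b) *Every alternating form on a lattice $V$ is induced by a split injection into a symplectic lattice. Two split injections $V\to L$ inducing the same form differ by an element of $\mathrm{Sp}(L\oplus L')$, for some symplectic $L'$.*

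*Proof.* (a) A non-zero vector lies in a hyperbolic plane. Project the other vectors to its complement and induct.

(b) Extend the form to $\hat V=V\oplus V^\vee$, with $V^\vee$ isotropic and paired with $V$ by evaluation. This lattice is symplectic, which proves the first claim. Given a split injection $u\colon V\to L$, choose $s\colon V^\vee\to L$ with $\omega(ua,s\lambda)=\lambda(a)$. Choose also $s'\colon V^\vee\to L'$ inducing the form $-s^*\omega$. Then $(a,\lambda)\mapsto(ua+s\lambda,s'\lambda)$ is an isometric embedding of $\hat V$ extending $u$. Any two such embeddings into the same lattice are conjugate. ∎

Let $\mathbf{SI}$ be the category of symplectic lattices and isometric embeddings. A *coefficient system* is a functor $M\colon\mathbf{SI}\to\mathbf{Ab}$. We write $M(g)=M(H(g))$ and $M_\infty=\operatorname{colim}_gM(g)$. An element is *supported on* $D$ if it comes from $M(D)$; it is then fixed by $\mathrm{Sp}(D^\perp)$. We put $\tau M=M(H(1)\oplus-)$, and the *difference functor* is $\delta M=\operatorname{Coker}(M\to\tau M)$.

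**Definition 1.2.** The system $M$ is *SI-finite* if there is an $r$ such that, for all $g\ge r$, the abelian group $M(g)$ is finitely generated, and is spanned by elements supported on symplectic sublattices of genus $r$. It is *FI-finite of height at most $r$* if the sublattices $H(I)$ with $|I|=r$ suffice.

Thus $M$ is FI-finite exactly when, after discarding finitely many values, $I\mapsto M(H(I))$ is a finitely generated FI-module. Finitely generated FI-modules over $\mathbb Z$ are noetherian [CEFN, Th. A]. So FI-finite systems are closed under subquotients and extensions. An FI-finite system with $M_\infty=0$ vanishes for $g\gg0$. Applying this to the kernel of $M\to\tau M$, we see that the stabilisation maps of an FI-finite system are injective for $g\gg0$.

The groups $H_k(\mathcal I_{g,1};\mathbb Z)$ form a coefficient system $\mathcal H_k$, because mapping classes with disjoint supports commute; see [PS, MPW].

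**Theorem 1.3** (Gaifullin [Ga]). *For $g\ge k+2$, the abelian group $\mathcal H_k(g)$ is finitely generated, and $(t-1)^{k+1}\mathcal H_k(g)=0$ for every transvection $t$.*

### 1.2. Partial Torelli groups and twisted Mumford-Morita-Miller classes

For $A=H(n)\subset H(\infty)$, let $\Gamma(A)\subset\Gamma_{\infty,1}$ be the subgroup acting trivially on $A$. It is an extension
$$1\to\mathcal I_{\infty,1}\to\Gamma(A)\to\mathrm{Sp}(A^\perp)\to1,\tag{1.1}$$
and conjugation by $\Gamma_{n,1}$ makes $\mathrm{Sp}(A)$ act on its homology.

Let $MT=MTSO(2)$ be the Madsen-Tillmann spectrum, which has one cell in each even dimension $\ge-2$. Write $BA=K(A,1)$, and put
$$X(A)=\Omega_0^\infty(MT\wedge BA_+)\simeq X(0)\times Y(A),\qquad Y(A)=\Omega^\infty_0(MT\wedge BA).$$

**Theorem 1.4** (Galatius and Randal-Williams [GRW, Th. 1.5]). *There is an acyclic map $B\Gamma(A)\to X(A)$, which is $\mathrm{Sp}(A)$-equivariant on homology. It is compatible with $B\Gamma(A)\to B\Gamma_{\infty,1}$ and the projection $X(A)\to X(0)$.*

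Let us explain this form of the statement. Consider the moduli space of oriented surfaces with one boundary circle and a $\pi_1$-surjective map to $BA$ which is constant on the boundary. Stabilise it by adding handles mapped to the base point. The cited theorem, in dimension two, says that the Pontryagin-Thom map to $\Omega^\infty(MT\wedge BA_+)$ is acyclic.

The space of maps $(\Sigma_{g,1},\partial)\to(BA,*)$ is homotopy equivalent to the set $\operatorname{Hom}(H(g),A)$. So the component containing the orthogonal projection onto $A$ is $B\Gamma(A)$. We translate its target to the base component. The compatibilities follow from the naturality of the Pontryagin-Thom map in $A$.

Now take $A=H(g)$. The capped-off surface bundle $\pi$ over $B\mathcal I_{g,1}$ comes with a map $\ell$ from its total space to $BA$. Let $e$ be its vertical Euler class. The *twisted Mumford-Morita-Miller classes* are
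$$\pi_!(e^i\cup\ell^*v)\in H^{2i+s-2}(\mathcal I_{g,1};\mathbb Z),\qquad v\in H^s(BA;\mathbb Z),\quad s\ge1,\quad 2i+s>2.$$
Up to normalisation, they are the components of the classes $m_{i,s}$ of [Ka1].

**Lemma 1.5.** *Let $p$ be odd. The classes $e_i$ define a map $X(0)\to\prod_{i\geq 1}K(R,2i)$ which is an isomorphism on $\pi_m\otimes R$ for $m<2p-5$. In degrees less than $2p-6$, the group $H^*(X(0);R)$ is torsion-free, and the ring $H^*(Y(A);\mathbb F_p)$ is generated by classes which pull back to the twisted Mumford-Morita-Miller classes.*

*Proof.* The stable stems have no $p$-torsion below degree $2p-3$. Hence the $p$-local Hurewicz map of $MT\wedge BA_+$ is an isomorphism in degrees less than $2p-5$. The homology of this spectrum is free, and dual to the products of the Thom class with the classes $e^i\otimes v$. In the stated range, $X(0)$ and $Y(A)$ are therefore $p$-locally products of spaces $K(R,m)$, whose fundamental classes pull back to the classes $\pi_!(e^i\cup \ell^*v)$. In this range, $K(R,m)$ has free graded-commutative cohomology on its fundamental class. ∎

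### 1.3. The stable symplectic group

Let $\mathbf P$ be the category of lattices and all linear maps. Let $\mathrm{Alt}(V)$ be the group of alternating forms on $V$. A functor on $\mathbf P$ is *polynomial of degree at most $d$* if its $(d+1)$st cross-effect vanishes.

**Theorem 1.6** (Djament and Vespa [DV1], Djament [Dj]).

1. *For every coefficient system $M$, there is a natural isomorphism $H_*(\mathrm{Sp}_\infty;M_\infty)\cong H_*(\mathrm{Sp}_\infty\times\mathbf{SI};M)$, with $\mathrm{Sp}_\infty$ acting trivially on the right-hand side.*
2. *For a polynomial functor $\Phi$ from $\mathbf P$ to $\mathbb Z[\frac12]$-modules, $H_*(\mathbf{SI};\Phi)\cong\operatorname{Tor}^{\mathbf P}_*(\mathbb Z[\mathrm{Alt}],\Phi)$.*

The plus construction $B\mathrm{Sp}_\infty^+$ is simply connected. It has a forgetful map to $B\mathrm{GL}_\infty(\mathbb Z)^+$, and a map to $BU$ classifying the Hodge bundle.

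**Theorem 1.7** ([FGV, §3], [We, Th. VI.10.1]). *Let $p$ be odd and $m>0$. These maps identify $\pi_m(B\mathrm{Sp}_\infty^+)\otimes R$ with*

- *$(K_m(\mathbb Z)\oplus\pi_mBU)\otimes R$ if $m\equiv2\pmod 4$;*
- *$K_m(\mathbb Z)\otimes R$ if $m\equiv3\pmod 4$;*
- *zero otherwise.*

*If $p>2j+1$, then $K_{4j-1}(\mathbb Z)\otimes R=0$, and $K_{4j-2}(\mathbb Z)\otimes R$ has the same order as $R/B_{2j}R$.*

## 2. Polynomiality framework and tools

In this section, we relate a coefficient system to its stable coinvariants. No mapping class group is involved.

### 2.1. Degree and stable coinvariants

**Definition 2.1.** Let $L$ be a symplectic lattice or $H(\infty)$, and let $d\ge-1$. Let $J_d(L)\subset\mathbb Z[\mathrm{Sp}(L)]$ be the two-sided ideal generated by the products
$$(\phi_0-1)\cdots(\phi_d-1),\qquad\phi_i\in\mathrm{Sp}(U_i),$$
where the *blocks* $U_0,\dots,U_d$ are pairwise orthogonal symplectic sublattices of genus at least $3$. A module *has degree $\le d$* if $J_d(L)$ annihilates it. A coefficient system $M$ has degree $\le d$ if $M_\infty$ does.

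Degree $\le-1$ means that the module is zero. In $H(\infty)$ the blocks can always be enlarged, so the condition on their genus plays no role there. A polynomial functor on $\mathbf P$ of degree at most $d$ has degree $\le d$ in this sense, since each of its non-zero cross-effects omits one of the blocks.

**Lemma 2.2.** *The ideal $J_d(L)$ is idempotent. It is generated by the products associated with any one family of blocks of genus $3$. Modules of degree $\le d$ are closed under subquotients and extensions.*

*Proof.* The augmentation ideals of the groups $\mathrm{Sp}(U_i)$ commute with each other. Each is idempotent because $\mathrm{Sp}(U_i)$ is perfect. This gives the first claim, and hence the last.

The group $\mathrm{Sp}(U_i)$ is normally generated by the symplectic group of any genus $3$ sublattice. All families of $d+1$ blocks of genus $3$ are conjugate. This gives the second claim. ∎

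Suppose that $M$ has degree $\le d$, and that $\xi$ is a product of $d$ factors $\phi_i-1$ whose blocks lie in $A$. Then
$$\xi(\psi-1)=(\psi-1)\xi=0\ \text{ on }M_\infty,\qquad\text{for all }\psi\in\mathrm{Sp}(A^\perp).\tag{2.1}$$

**Lemma 2.3.** *If $M$ has degree $\le d$, with $d\geq 0$, then $\delta M$ has degree $\le d-1$.*

*Proof.* Identify $(\tau M)_\infty$ with $M_\infty$, viewed as a module over $\mathrm{Sp}(H(1)^\perp)$. Take $\xi$ as in (2.1) with $A\perp H(1)$, and take $x$ supported on $H(1)\oplus A$. Then $\xi x$ is fixed by the exchange of $H(1)$ with a new plane orthogonal to $H(1)\oplus A$. So $\xi x$ is supported on a sublattice of $H(1)^\perp$, and vanishes in $(\delta M)_\infty$. ∎

The *stable coinvariants* of $M$ at a symplectic lattice $A$ are the $\mathrm{Sp}(A)$-module
$$GM(A)=\operatorname{colim}_hH_0\big(\mathrm{Sp}_{2h}(\mathbb Z);M(A\oplus H(h))\big).$$
For $A\subset H(\infty)$, this is $H_0(\mathrm{Sp}(A^\perp);M_\infty)$. In particular, $GM(A)$ is a quotient of $GM(A')$ when $A\subset A'$. We write $\eta\colon M(A)\to GM(A)$ for the canonical map.

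### 2.2. A polynomiality criterion

**Proposition 2.4.** *Let $M$ be SI-finite, and suppose that transvections act unipotently on $M(g)$ for $g\gg0$. If $GM(A)$ has degree $\le d$ for every $A$, then $M$ has degree $\le d$ and is FI-finite.*

*Proof.* Put $N(L)=J_d(L)M(L)$. This is a subfunctor of $M$, and $M/N$ has degree $\le d$. By Lemma 2.2, we have $N(L)=J_d(L)N(L)$. Let $r$ be as in Definition 1.2.

*Step 1: $N$ is SI-finite.* By Lemma 2.2, $N(g)$ is spanned by translates of elements $\xi x$, where $\xi$ comes from a fixed family of $d+1$ blocks of genus $3$ and $x$ is supported in genus $r$. By Lemma 1.1(a), the blocks and the support of $x$ lie in a symplectic sublattice $D$ of genus $s=3d+3+2r$. Then $\xi x$ comes from $N(D)$.

*Step 2: $GN=0$.* There is an exact sequence of $\mathrm{Sp}(A)$-modules
$$H_1\big(\mathrm{Sp}(A^\perp);(M/N)_\infty\big)\to GN(A)\to GM(A).$$
Both ends have degree $\le d$, so $GN(A)$ does too. Hence $N(A)=J_d(A)N(A)$ maps to zero in $GN(A)$, for every $A$. Now any element of $N_\infty$ is supported on some $A'\supset A$. It vanishes in $GN(A')$, and therefore in the quotient $GN(A)$.

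*Step 3: $N(g)=0$ for $g\gg0$.* Put $A=H(s)$, and let $Q_g$ be the coinvariants of $N(g)$ under the symplectic group of $A^\perp\cap H(g)$. By Lemma 1.1(a), this group can move any symplectic sublattice of genus $s$ into $H(3s)$. So $Q_{3s}\to Q_g$ is onto for $g\ge3s$. The group $Q_{3s}$ is finitely generated and $\operatorname{colim}Q_g=GN(A)=0$. Hence $Q_g=0$ for $g\gg0$.

Suppose that $N(g)\ne0$ for such a large $g$. Being a finitely generated abelian group, $N(g)$ has a finite simple quotient module $V$, of some characteristic $p$. By the congruence subgroup property [BMS], the action on $V$ factors through some $\mathrm{Sp}_{2g}(\mathbb Z/m)$. Transvections act on $V$ with $p$-power order, so the factors of this group at primes other than $p$ act trivially. Normal $p$-subgroups act trivially as well.

Thus $V$ is a simple $\mathbb F_p[\mathrm{Sp}_{2g}(\mathbb F_p)]$-module. Such modules are self-dual: they are restrictions of simple highest weight modules, and $-1$ lies in the Weyl group [Hu].

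By Step 1, $V$ is generated by the image of $N(A)$. It therefore has a non-zero vector fixed by the symplectic group of $A^\perp\cap H(g)$. By self-duality, it has non-zero coinvariants under that group. This contradicts $Q_g=0$. We conclude that $J_d(H(g))M(g)=0$ for $g\gg0$.

*Step 4: $M$ is FI-finite.* Put $b=2r+3$ and take $g\gg 0$. Let $x\in M(g)$ be supported on $D$ of genus $r$, and let $I$ be the smallest set with $D\subset H(I)$. If $|I|\ge(d+1)b$, choose disjoint subsets $I_0,\dots,I_d\subset I$ of size $b$. By Lemma 1.1(a), some $\phi_i\in\mathrm{Sp}(H(I_i))$ carries the projection of $D$ to $H(I_i)$ into the span of $2r$ handles.

The relation $\prod_i(\phi_i-1)x=0$ expresses $x$ through elements supported on the lattices $(\prod_{i\in S}\phi_i)D$ with $S\neq\emptyset$. Each of these lattices involves fewer handles than $D$. By induction on $|I|$, the group $M(g)$ is spanned by elements supported on $(d+1)b$ handles. ∎

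### 2.3. Central stability homology

For $q\ge-1$, let $W_q(L)$ be the set of $(q+1)$-tuples $f$ of isometric embeddings $H(1)\to L$ with pairwise orthogonal images. Write $f^\perp$ for the complement of these images. The connectivity of the semi-simplicial set $W_\bullet(L)$ tends to infinity with the genus of $L$ [MvdK]. Put
$$C_q(M;L)=\bigoplus_{f\in W_q(L)}M(f^\perp),$$
with differential the alternating sum of the maps which forget an entry. The next result is due to [MPW, MPP]. We include a proof for the form that we need.

**Proposition 2.5.** *If $M$ is FI-finite, then for each $q$ we have $H_q(C_\bullet(M;L))=0$ once the genus of $L$ is large.*

*Proof.* We induct on $q$, and for fixed $q$ on the height of $M$. Note that $\tau M$ is FI-finite, and that $\delta M$ has smaller height, or is zero if $M$ has height $0$.

Consider the double complex whose $(a,q)$-term, for $a,q\ge-1$, is the sum of the groups $M(f'^\perp)$ over the orthogonal pairs $(f,f')\in W_a(L)\times W_q(L)$. For fixed $f'$, we obtain the augmented chains of $W_\bullet(f'^\perp)$ with constant coefficients. So the total homology vanishes in any given degree once the genus is large. The other spectral sequence has
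$$E^1_{a,q}=\bigoplus_{f\in W_a(L)}H_q\big(C_\bullet(\tau^{a+1}M;f^\perp)\big).$$
By induction, the relevant terms in the rows below $q$ vanish. Hence $d^1\colon E^1_{0,q}\to E^1_{-1,q}=H_q(C_\bullet(M;L))$ is onto.

The sequence $0\to M\to\tau M\to\delta M\to0$ is exact in large genus. By the induction on the height, $H_q(C_\bullet(M;f^\perp))\to H_q(C_\bullet(\tau M;f^\perp))$ is therefore onto for each $f\in W_0(L)$. Its composite with $d^1$ is induced by the inclusion $f^\perp\subset L$. This chain map is null-homotopic, by $(f',x)\mapsto((f,f'),x)$. So $d^1=0$, and the result follows. ∎

### 2.4. Exactness at large primes

The next proposition is a variant of the classification theorem of [DV2]. The cancellation in its proof follows an idea of Scorichenko; see [Dj].

**Proposition 2.6.** *Let $M$ have degree $\le d$, with $d\ge0$. Then $GM$ extends to a polynomial functor on $\mathbf P$ of degree at most $d$. The map $\eta$ is natural on $\mathbf{SI}$, and its kernel and cokernel have degree $\le d-1$.*

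*Proof.* Let $u\colon D\to A$ be any linear map between symplectic lattices, and let $x\in M(D)$. By Lemma 1.1(b), there is an isometric embedding $f=(u,v)\colon D\to A\oplus L$. Let $\langle u,x\rangle\in GM(A)$ be the class of $f_*x$. We claim that it does not depend on $f$.

Among the lifts with $v$ split injective, this follows from Lemma 1.1(b). Put $A'=A\oplus L$. It suffices to show that the class is unchanged when $f$ is replaced by $(f,\iota f)$, where $\iota$ is a split injection of $A'$ into a new symplectic lattice, with isotropic image. For any linear map $\iota$ of $A'$ with isotropic image in such a lattice, write $y_\iota=(f,\iota f)_*x$.

Take new orthogonal blocks $U_0,\dots,U_d$, where $U_i$ has a Lagrangian $P_i\cong A'\oplus A'$. Let $\iota_i,\kappa_i\colon A'\to P_i$ be the two inclusions, and choose $\phi_i\in\mathrm{Sp}(U_i)$ with $\phi_i\kappa_i=\kappa_i+\iota_i$. Put $\kappa=\sum_i\kappa_i$ and $\iota_S=\sum_{i\in S}\iota_i$. The relation $\prod_i(1-\phi_i)y_\kappa=0$ holds after stabilisation, and reads
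$$\sum_{S\subset\{0,\dots,d\}}(-1)^{|S|}y_{\kappa+\iota_S}=0.$$
The automorphism $(a,z)\mapsto(a,z-\kappa a)$ of $A'\oplus\bigoplus_iP_i$ preserves the form. By Lemma 1.1(b), it extends stably to a symplectic automorphism. Applying this extension gives $\sum_S(-1)^{|S|}y_{\iota_S}=0$.

For $S\ne\emptyset$, the map $\iota_S$ is a split injection with isotropic image, so all these $y_{\iota_S}$ have the same class in $GM(A)$. Their coefficients add up to $-1$. This common class is therefore that of $y_0=f_*x$, which proves the claim.

It follows that $\langle uj,x\rangle=\langle u,j_*x\rangle$ for isometric $j$. For a linear map $w\colon A\to A''$ of symplectic lattices, the rule $x\mapsto\langle w\circ\mathrm{pr}_A,x\rangle$ on $M(A\oplus H(h))$ thus descends to a map $GM(w)$. It satisfies $GM(w)\langle u,x\rangle=\langle wu,x\rangle$. So $GM$ is a functor for all linear maps, and $\eta=\langle\mathrm{id},-\rangle$ is natural. The functor extends to lattices of odd rank by taking retracts.

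Let $A=U_0\oplus\dots\oplus U_d$, and let $\pi_i$ be the projection which kills $U_i$. It is lifted by the exchange $\sigma_i$ of $U_i$ with a new copy of itself. Since $\prod_i(1-\sigma_i)$ acts as zero stably, we get $\prod_i(1-GM(\pi_i))=0$. So the $(d+1)$st cross-effect vanishes.

Finally, let $\xi$ be as in (2.1). If $x\in M(A)$ and $\eta(x)=0$, then in $M_\infty$ the element $x$ is a sum of terms $(\psi-1)x'$ with $\psi\in\mathrm{Sp}(A^\perp)$. Hence $\xi x=0$ in $M_\infty$, which deals with the kernel.

For the cokernel, let $x\in M(A\oplus H(h))$ represent $\bar x\in GM(A)$. The image of $\xi\bar x$ in $GM(A\oplus H(h))$ is the class of $\sigma\xi x$, where $\sigma$ exchanges $H(h)$ with a new copy. By (2.1), this class is $\eta(\xi x)$. ∎

Let $\mathcal S$ be the homotopy fibre of $B\mathrm{Sp}_\infty\to B\mathrm{Sp}_\infty^+$. It is acyclic, and its fundamental group surjects onto $\mathrm{Sp}_\infty$.

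**Proposition 2.7.** *Let $p$ be odd, and let $M$ be a coefficient system of $R$-modules of degree $\le d<p$. Then $H_i(\mathcal S;M_\infty)=0$ for $0<i\le2p-2-d$.*

*Proof. Step 1: tensor powers.* Put $T(V)=V^{\otimes d}\otimes R$. By Theorem 1.6(2) and the adjunction between sum and diagonal, $H_*(\mathbf{SI};T)$ is the Tor over $\mathbf P^d$ of the functors
$$R[\mathrm{Alt}(V_1\oplus\dots\oplus V_d)]=\bigotimes_iR[\mathrm{Alt}(V_i)]\otimes\bigotimes_{i<j}R[V_i^\vee\otimes V_j^\vee]\qquad\text{and}\qquad V_1\otimes\dots\otimes V_d\otimes R.$$
Split each group algebra as $R$ plus its augmentation ideal. We obtain a sum over graphs on $\{1,\dots,d\}$, with loops allowed. A graph contributes zero in each of the following cases.

- Some vertex meets no edge. The first functor is then constant in that variable, while the second vanishes at $0$.
- Some vertex meets two distinct edges. Pirashvili's lemma [Pi] says that Tor vanishes between an additive functor and a tensor product of two reduced functors with free values.
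- Some vertex meets only a loop. The automorphism $-1$ of that variable acts trivially on the first functor and by $-1$ on the second, and $2$ is invertible.

Only the perfect matchings remain. The functor $R[V_1^\vee\otimes V_2^\vee]$ is representable in $V_1$. So each edge contributes a derived tensor factor computing $\operatorname{Tor}^{\mathbf P}_*((-)^\vee,\mathrm{Id})\otimes R$, the $p$-local Mac Lane homology of $\mathbb Z$. That homology is $\mathbb Z$ in degree $0$, is $\mathbb Z/j$ in degree $2j-1$, and vanishes otherwise (Bökstedt; see [FP]). Hence $Z=H_0(\mathbf{SI};T)$ is $R$-free, and $H_i(\mathbf{SI};T)=0$ for $0<i\le2p-2$.

View $Z$ as a constant system. As $\mathbf{SI}$ has an initial object, $T\to Z$ induces on $H_i(\mathbf{SI};-)$ an isomorphism for $i\le2p-2$ and a surjection for $i=2p-1$. By Theorem 1.6(1), the same holds for $H_i(\mathrm{Sp}_\infty;T_\infty)\to H_i(\mathrm{Sp}_\infty;Z)$. So $T_\infty\to Z$ is onto, and its kernel $T'$ satisfies $H_i(\mathrm{Sp}_\infty;T')=0$ for $i\le2p-2$.

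The lowest non-zero group $H_i(\mathcal S;T')$ survives in the Serre spectral sequence over the simply connected base $B\mathrm{Sp}_\infty^+$. Thus $H_i(\mathcal S;T')=0$ for $i\le2p-2$. The modules $T'$ and $Z$ are $R$-free and $\mathcal S$ is acyclic. By universal coefficients, for every $R$-module $W$ with trivial action,
$$H_i(\mathcal S;W\otimes T_\infty)=0\qquad\text{for }0<i\le2p-2.\tag{2.2}$$

*Step 2: induction on $d$.* For $d\le0$, the action is trivial and $\mathcal S$ is acyclic. For $d\ge1$, the $d$th cross-effect of $GM$ is multi-additive, so it has the form $W\otimes V_1\otimes\dots\otimes V_d$. The diagonal gives a natural map $GM\to\Phi=(W\otimes T)^{\mathfrak S_d}$, which is an isomorphism on $d$th cross-effects. Its kernel and cokernel thus have degree $\le d-1$. With Proposition 2.6, we get an exact sequence
$$0\to M'\to M\to\Phi\to M''\to0$$
in which $M'$ and $M''$ have degree $\le d-1$. Since $d!$ is invertible, $\Phi$ is a summand of $W\otimes T$, so (2.2) applies to it. By induction, $H_i(\mathcal S;M'_\infty)$ and $H_{i+1}(\mathcal S;M''_\infty)$ vanish for $0<i\le2p-2-d$. The result follows. ∎

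**Corollary 2.8.** *Let $p$ be odd. On coefficient systems of $R$-modules of degree $\le p-1$, the functor $G$ is exact. If such a system $M$ is FI-finite, then $\eta\colon M(g)\to GM(H(g))$ is injective for $g\gg0$. In particular, if $GM=0$, then $M(g)=0$ for $g\gg0$.*

*Proof.* Exactness is the case $i=1$ of Proposition 2.7, applied to the systems $M(A\oplus-)$.

Let $N=\operatorname{Ker}\eta$. The map $GN\to GM$ is injective by exactness. It is also zero, because $\langle u,x\rangle=GM(u)\eta(x)$. So $GN=0$, and $N$ is the kernel of its own map $\eta$. Proposition 2.6 then lowers the degree of $N$ repeatedly, until $N_\infty=0$. Since $N$ is FI-finite, it vanishes for $g\gg0$. ∎

**Example 2.9.** The restriction on $p$ cannot be dropped. The unit tangent bundle homology $\tilde H(g)$ of [KS1], reduced mod $2$, is the space of affine functions on the spin structures. It is a coefficient system of degree $1$, and it embeds in $\mathcal H_1$ for $g\geq 3$ by [Jo]. Since no spin structure is invariant in genus at least $2$, the map $\eta$ kills the class of the fibre.

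## 3. Stable homology computations

In this section, we prove the three theorems of the introduction.

### 3.1. Polynomiality over the integers

**Lemma 3.1.** *The $\mathrm{Sp}(A)$-module $H_k(\Gamma(A);\mathbb Z)$ has degree $\le3k$.*

*Proof.* By Theorem 1.4, we may consider $H_k(X(A);\mathbb Z)$ instead. Let $U_0,\dots,U_{3k}$ be orthogonal blocks in $A$, and let $U_{3k+1}$ be their complement. The stable splitting of $BA_+$ gives a decomposition
$$X(A)\simeq\prod_{S\subset\{0,\dots,3k+1\}}Y_S,\qquad Y_S=\Omega_0^\infty\Big(MT\wedge\bigwedge_{i\in S}BU_i\Big),$$
which is natural in each $U_i$ up to homotopy. The reduced homology of $Y_S$ vanishes below degree $\max(1,|S|-2)$, and this number is at least $|S|/3$.

The homology of the product is the sum, over families $\mathcal F$ of subsets, of the reduced homology of $\bigwedge_{S\in\mathcal F}Y_S$. A family contributes to degree $k$ only if $\sum_{S\in\mathcal F}|S|\le3k$. Some $i\le3k$ then lies in no member of $\mathcal F$, and $\mathrm{Sp}(U_i)$ acts trivially on that summand. So $\prod_{i=0}^{3k}(\phi_i-1)$ annihilates every summand. ∎

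**Theorem 3.2.** *The coefficient system $\mathcal H_k$ is FI-finite and has degree $\le3k$.*

*Proof.* The case $k=0$ is clear. Assume the result for all $j<k$.

We first show that $\mathcal H_k$ is SI-finite, by the method of [PS, MPW]. The group $\Gamma_{g,1}$ acts on a semi-simplicial set with $q$-simplices $\Gamma_{g,1}/\Gamma_{g-q-1,1}$, whose connectivity tends to infinity with $g$ [HV; RWW, §5.6]. Its quotient by $\mathcal I_{g,1}$ is $W_\bullet(H(g))$, and the stabilisers in $\mathcal I_{g,1}$ are Torelli groups of lower genus. The equivariant homology spectral sequence of the augmented object therefore has
$$E^2_{q,j}=H_q\big(C_\bullet(\mathcal H_j;H(g))\big),\qquad q\ge-1.$$
It converges to zero in any given total degree once $g$ is large.

By Proposition 2.5, we have $E^2_{q,k-q}=0$ for $q\ge1$ and $g\gg0$. Hence $E^2_{-1,k}=0$. This means that, for $g\gg0$, the group $\mathcal H_k(g)$ is spanned by elements supported in genus $g-1$. Together with Theorem 1.3, this shows that $\mathcal H_k$ is SI-finite.

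Next, consider the Lyndon-Hochschild-Serre spectral sequence of (1.1):
$$E^2_{i,j}=H_i\big(\mathrm{Sp}(A^\perp);(\mathcal H_j)_\infty\big)\Longrightarrow H_{i+j}(\Gamma(A);\mathbb Z).$$
It is a spectral sequence of $\mathrm{Sp}(A)$-modules. For $j<k$, the term $E^2_{i,j}$ has degree $\le3j$, because $J_{3j}(A)$ annihilates its coefficients. By Lemma 3.1, $E^\infty_{0,k}$ has degree $\le3k$. By Lemma 2.2, so does $E^2_{0,k}=G\mathcal H_k(A)$. Theorem 1.3 now allows us to apply Proposition 2.4, which ends the induction. ∎

*Proof of Theorem A.* The first assertion is FI-finiteness, and (1) follows from §1.1. The torsion subfunctor of $\mathcal H_k$ is FI-finite, which together with Theorem 1.3 gives (3).

For (2), it suffices to treat the prime fields. By universal coefficients, $H_k(\mathcal I_{g,1};\mathbb F_p)$ defines an FI-finite system of degree $\le3k$. By Lemma 2.3, the functor $\delta^{3k+1}$ applied to this system, or to $\mathcal H_k$, vanishes for $g\gg0$. All the stabilisation maps involved are eventually injective. So the dimension, or the rank, is eventually a polynomial of degree at most $3k$.

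For the lower bound, recall that the Johnson homomorphism $\mathcal I_{g,1}\to\Lambda^3H(g)$ is onto for $g\geq 3$ [Jo]. Let $a_i$ be a basis vector of the $i$th handle. Given $k$ disjoint triples of handles, there are $k$ elements of $\mathcal I_{g,1}$, with disjoint supports, whose images are the corresponding products $a_i\wedge a_j\wedge a_l$. They commute, and so define a class in $H_k(\mathcal I_{g,1};\mathbb K)$. As the set of triples varies, these classes map to distinct basis vectors of $\Lambda^k\Lambda^3H(g)\otimes\mathbb K$. Their number has order $g^{3k}$. ∎

### 3.2. Computation at large primes

Fix $k\ge1$ and a prime $p>3k+3$. By Theorem 1.4, $X(0)$ is the plus construction of $B\Gamma_{\infty,1}$. Let $F$ be the homotopy fibre of the induced map $X(0)\to B\mathrm{Sp}_\infty^+$. It is a connected nilpotent space of finite type, and there is a canonical map $B\mathcal I_{\infty,1}\to F$.

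**Proposition 3.3.** *For $g\gg0$, there are monomials $y_\alpha$ in the twisted Mumford-Morita-Miller classes which form a basis of $H^*(\mathcal I_{g,1};\mathbb F_p)$ over $H^*(F;\mathbb F_p)$ in degrees at most $k+1$.*

*Proof.* Put $n=k+1$, so that $3n<p$. Let $\bar{\mathcal H}_j$ be the system $H_j(\mathcal I_{g,1};\mathbb F_p)$, which is FI-finite of degree $\le3j$.

Let $Z_A$ be the homotopy fibre of $B\Gamma(A)\to B\mathrm{Sp}_\infty^+$. By Theorem 1.4, this map factors through $X(A)\simeq X(0)\times Y(A)$ and the projection to $X(0)$. We obtain an acyclic map $Z_A\to F\times Y(A)$.

The inclusion $\mathrm{Sp}(A^\perp)\subset\mathrm{Sp}_\infty$ is a homology isomorphism, so it induces an equivalence of plus constructions. Hence (1.1) gives a fibration $B\mathcal I_{\infty,1}\to Z_A\to\mathcal S$, where $\mathcal S$ is now formed from $\mathrm{Sp}(A^\perp)\cong\mathrm{Sp}_\infty$. Its spectral sequence is
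$$E^2_{i,j}=H_i\big(\mathcal S;(\bar{\mathcal H}_j)_\infty\big)\Longrightarrow H_{i+j}(F\times Y(A);\mathbb F_p).$$
For $j\le n$, Proposition 2.7 gives $E^2_{i,j}=0$ when $0<i\le2p-2-3j$. This includes all $0<i\le n+1-j$. The edge map is therefore an isomorphism
$$G\bar{\mathcal H}_j(A)\cong H_j(F\times Y(A);\mathbb F_p),\qquad j\le n.\tag{3.1}$$

Take $A=H(g)$ with $g\gg0$. By Corollary 2.8 and (3.1), the map $B\mathcal I_{g,1}\to F\times Y(A)$ is injective on mod $p$ homology in degrees $\le n$. It is thus surjective on mod $p$ cohomology in these degrees. By Lemma 1.5, monomials in the twisted classes generate $H^*(\mathcal I_{g,1};\mathbb F_p)$ over $\mathcal B=H^*(F;\mathbb F_p)$ in this range. Choose a minimal generating set $\{y_\alpha\}$ of such monomials.

This set is a basis in degrees $\le n$ provided that $\operatorname{Tor}_1^{\mathcal B}(\mathbb F_p,H^*(\mathcal I_{g,1};\mathbb F_p))$ vanishes in internal degrees $m\le n$. By the bar construction, the dual of this group is the middle homology of
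$$\bar{\mathcal H}_m\to\bigoplus_{a>0}\mathcal B_a^\vee\otimes\bar{\mathcal H}_{m-a}\to\bigoplus_{a,b>0}\mathcal B_a^\vee\otimes\mathcal B_b^\vee\otimes\bar{\mathcal H}_{m-a-b},\tag{3.2}$$
evaluated in genus $g$. The classes of $\mathcal B$ extend over $Z_0$, so their restrictions to $\mathcal I_{\infty,1}$ are $\mathrm{Sp}_\infty$-invariant. Hence (3.2) is a complex of coefficient systems, all FI-finite of degree $\le3n$.

By (3.1), applying $G$ gives the corresponding complex for $H^*(F\times Y(A);\mathbb F_p)$. That module is free over $\mathcal B$, so the resulting complex is exact in the middle. By Corollary 2.8, the middle homology of (3.2) vanishes for $g\gg0$. ∎

The role of Bernoulli numbers in the comparison between mapping class groups and symplectic K-theory is discussed in [FGV]. We need the following consequence of Theorem 1.7.

**Proposition 3.4.** *There is a map $F\to\mathbf E$ which is an isomorphism on $\pi_m\otimes R$ for $m\le k+1$.*

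*Proof.* Let $1\le j\le(k+4)/4$, and put $\mathsf K_j=K_{4j-2}(\mathbb Z)\otimes R$. We use two classes on $B\mathrm{Sp}_\infty^+$ of degree $4j-2$.

The first is $s_j=(2j-1)!\,\mathrm{ch}_{2j-1}$ of the Hodge bundle. It takes a unit value on the generator of $\pi_{4j-2}BU$. By Mumford's formula [Mu], its pullback to $X(0)$ is $\pm\frac{B_{2j}}{2j}e_{2j-1}$. This identity holds with coefficients in $R$, since the cohomology group concerned is torsion-free by Lemma 1.5.

For the second, recall that a connective $p$-local spectrum splits into Eilenberg-Mac Lane spectra below degree $2p-2$. So there is a class in $H^{4j-2}(B\mathrm{GL}_\infty(\mathbb Z)^+;\mathsf K_j)$ inducing the canonical map on $\pi_{4j-2}$. Let $\chi_j$ be its pullback to $B\mathrm{Sp}_\infty^+$.

We use the index theorem of Dwyer, Weiss and Williams [DWW] for smooth bundles. It says that the K-theory class of the alternating sum of the fibrewise homology is the image of the Becker-Gottlieb transfer under the unit map $QS^0\to K(\mathbb Z)$. For surface bundles, this means that $B\Gamma_{g,1}\to B\mathrm{GL}_\infty(\mathbb Z)^+$ factors through $Q_0S^0$, up to sign. That space has no reduced $R$-homology below degree $2p-3$. So $\chi_j$ vanishes on $X(0)$.

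We obtain a homotopy commutative square
$$\begin{array}{ccc}X(0)&\xrightarrow{\ (e_{2j-1},\,e_{2j})\ }&\prod_jK(R,4j-2)\times K(R,4j)\\ \big\downarrow&&\big\downarrow\\ B\mathrm{Sp}_\infty^+&\xrightarrow{\ (s_j,\,\chi_j)\ }&\prod_jK(R,4j-2)\times K(\mathsf K_j,4j-2).\end{array}$$
The right-hand map is multiplication by $\pm B_{2j}/2j$ on the first factors and is trivial otherwise. Its homotopy fibre is $\mathbf E$. By Lemma 1.5 and Theorem 1.7, both horizontal maps are isomorphisms on $\pi_m\otimes R$ for $m\le k+2$. The five lemma ends the proof. ∎

*Proof of Theorem B.* The monomials $y_\alpha$ of Proposition 3.3 are integral classes. Cap product with cocycles representing them, followed by the map to $F$, defines a map of singular chain complexes
$$C_*(B\mathcal I_{g,1};R)\to\bigoplus_\alpha C_{*-|y_\alpha|}(F;R).$$
It is an isomorphism on mod $p$ homology in degrees $\le k+1$. The homology groups in these degrees are finitely generated. By Nakayama's lemma, the mapping cone has no homology in degrees $\le k+1$.

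The map is therefore an isomorphism in degrees $\le k$, both on homology and on cohomology with coefficients in $R$ or $\mathbb F_p$. By Proposition 3.4, we may replace $F$ by $\mathbf E$ in these degrees. In this range, the rational cohomology of $\mathbf E$ is polynomial on one generator in each degree $4j$. Comparing ranks shows that exactly $\beta_b(g)$ of the $y_\alpha$ have degree $b$. ∎

### 3.3. Torsion and Bernoulli numbers

*Proof of Theorem C.* By Theorem A(2), $\beta_b(g)$ is eventually a polynomial of degree $3b$ with positive leading coefficient. So $\beta_b(g)>0$ for $b\le k$ and $g\gg0$, and $\beta_0(g)=1$. By Theorem B, $H_k(\mathcal I_{g,1};R)$ has torsion if and only if $H_m(\mathbf E;R)$ has torsion for some $m\le k$.

The factors $K(R,4j)$ have free homology in these degrees. Hence torsion occurs exactly when $T_j\ne0$ for some $j$ with $4j-3\le k$. For the least such $j$, the first torsion subgroup is $T_j$, in degree $4j-3$. By Theorem 1.7, $T_j\ne0$ if and only if $p$ divides the numerator of $B_{2j}$. By Theorem A(3), only finitely many primes need to be considered, so one genus bound serves for all of them.

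The numerators of $B_2,B_4,\dots,B_{12}$ are, up to sign, $1,1,1,1,5,691$. The prime $5$ is outside the range considered. For $p=691$, both summands of $T_6$ have order $691$. This gives the statements for $k\le21$.

Finally, take $k=22$ and $p=691$. By the square in the proof of Proposition 3.4, the restriction of $e_{11}$ is the pullback of a generator of $H^{22}(K(R/B_{12}R,21);R)\cong\mathbb Z/691$. By Theorem B, the map $H^{22}(\mathbf E;R)\to H^{22}(\mathcal I_{g,1};R)$ is injective. So $e_{11}$ has order $691$. ∎

## References

[BMS] H. Bass, J. Milnor, J.-P. Serre, *Solution of the congruence subgroup problem for $SL_n$ ($n\ge3$) and $Sp_{2n}$ ($n\ge2$)*, Publ. Math. IHÉS 33 (1967).

[CEFN] T. Church, J. Ellenberg, B. Farb, R. Nagpal, *FI-modules over Noetherian rings*, Geom. Topol. 18 (2014).

[CF] T. Church, B. Farb, *Representation theory and homological stability*, Adv. Math. 245 (2013).

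[Dj] A. Djament, *Sur l'homologie des groupes unitaires à coefficients polynomiaux*, J. K-Theory 10 (2012).

[DV1] A. Djament, C. Vespa, *Sur l'homologie des groupes orthogonaux et symplectiques à coefficients tordus*, Ann. Sci. Éc. Norm. Supér. 43 (2010).

[DV2] A. Djament, C. Vespa, *Foncteurs faiblement polynomiaux*, Int. Math. Res. Not. (2019).

[DWW] W. Dwyer, M. Weiss, B. Williams, *A parametrized index theorem for the algebraic K-theory Euler class*, Acta Math. 190 (2003).

[FGV] T. Feng, S. Galatius, A. Venkatesh, *The Galois action on symplectic K-theory*, Invent. Math. 230 (2022).

[FP] V. Franjou, T. Pirashvili, *On the Mac Lane cohomology for the ring of integers*, Topology 37 (1998).

[Ga] A. Gaifullin, *Finite generation, algebraicity, and representation stability for homology of Torelli groups*, arXiv:2606.13517.

[GRW] S. Galatius, O. Randal-Williams, *Homological stability for moduli spaces of high dimensional manifolds. II*, Ann. of Math. 186 (2017).

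[Hu] J. Humphreys, *Modular representations of finite groups of Lie type*, Cambridge University Press, 2006.

[HV] A. Hatcher, K. Vogtmann, *Tethers and homology stability for surfaces*, Algebr. Geom. Topol. 17 (2017).

[Jo] D. Johnson, *The structure of the Torelli group III: The abelianization of $\mathcal I$*, Topology 24 (1985).

[Ka1] N. Kawazumi, *A generalization of the Morita-Mumford classes to extended mapping class groups for surfaces*, Invent. Math. 131 (1998).

[Ka2] N. Kawazumi, *On the stable cohomology algebra of extended mapping class groups for surfaces*, Adv. Stud. Pure Math. 52 (2008).

[KRW] A. Kupers, O. Randal-Williams, *On the cohomology of Torelli groups*, Forum Math. Pi 8 (2020), and its corrigendum.

[KS1] N. Kawazumi, A. Soulié, *Stable twisted cohomology of the mapping class groups in the unit tangent bundle homology*, arXiv:2211.02793.

[KS2] N. Kawazumi, A. Soulié, *Stable twisted cohomology of the mapping class groups in the exterior powers of the unit tangent bundle homology*, arXiv:2311.01791.

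[MP] D. Minahan, A. Putman, *The second rational homology of the Torelli group*, preprint, 2025.

[MPP] J. Miller, P. Patzt, D. Petersen, *Representation stability, secondary stability, and polynomial functors*, arXiv:1910.05574.

[MPW] J. Miller, P. Patzt, J. Wilson, *Central stability for the second homology of Torelli groups and congruence subgroups*, Adv. Math. 354 (2019).

[Mu] D. Mumford, *Towards an enumerative geometry of the moduli space of curves*, Progr. Math. 36 (1983).

[MvdK] B. Mirzaii, W. van der Kallen, *Homology stability for unitary groups*, Doc. Math. 7 (2002).

[MW] I. Madsen, M. Weiss, *The stable moduli space of Riemann surfaces: Mumford's conjecture*, Ann. of Math. 165 (2007).

[Pi] T. Pirashvili, *Introduction to functor homology*, Panor. Synthèses 16 (2003).

[PS] A. Putman, S. Sam, *Representation stability and finite linear groups*, Duke Math. J. 166 (2017).

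[Pu] A. Putman, *Partial Torelli groups and homological stability*, Algebr. Geom. Topol. 23 (2023).

[RWW] O. Randal-Williams, N. Wahl, *Homological stability for automorphism groups*, Adv. Math. 318 (2017).

[Vl] A. Vladimirov, *Torsion in the homology of the Torelli group and the Birman-Craggs-Johnson homomorphism*, arXiv:2607.02107.

[We] C. Weibel, *The K-book*, Grad. Stud. Math. 145, American Mathematical Society, 2013.
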